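\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lema}[thm]{Lemma}
\newtheorem{claim}{Claim}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\db}{\bar\partial}
\newcommand{\dist}{\operatorname{dist}}

\title{\textbf{A proof of Yudovich's conjecture on isochronal flows using the continuation of period annuli}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove Yudovich's conjecture that elliptical vortices are the only isochronal planar flows with constant vorticity. It is deduced from a continuation theorem: a family of closed streamlines of such a flow can be continued as long as its period function can.
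\end{abstract}

\section{Introduction and main results}

A steady incompressible flow in a planar domain $\Omega$ is a Hamiltonian system
\begin{equation}\label{flow}
\dot x=-\psi_y,\qquad \dot y=\psi_x .
\end{equation}
It solves the Euler equations whenever the vorticity $\Delta\psi$ is constant. Up to a factor, each bounded simply connected domain carries exactly one such flow with $\psi=0$ on the boundary. Neighboring streamlines usually have different periods, and this shear is a source of the gradual loss of smoothness of ideal fluids studied by Yudovich~\cite{Yud}. The flow is called \emph{isochronal} if all the particles are back at their initial positions after a common time. Isochronal Euler flows are closed geodesics of the group of area-preserving diffeomorphisms, see~\cite{DMSY}. The basic example is the elliptical vortex $\psi=x^2/a^2+y^2/b^2$, with period $\pi ab$. Yudovich conjectured that there are no other examples with constant vorticity. We take this statement from the survey of Drivas and Elgindi~\cite{DE}, who also report preliminary computations with power series suggesting a second branch of examples. We do not know of any earlier proof, even for domains close to a given non-circular ellipse.

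In this paper we prove the conjecture, with no assumption on the shape or the regularity of the domain. The strategy comes from the proof of Bertrand's theorem by Ortega and Rojas~\cite{OR}. They use analyticity to spread isochronicity from a neighborhood of an equilibrium to the whole period annulus. A global version of Urabe's theory~\cite{Urabe} then gives a condition at the outer boundary of the annulus, and only two of their potentials satisfy it. We too will decide the question at the outer boundary. The new difficulty is that the potentials in~\cite{OR} are by then explicit functions on a half-line, while $\psi$ contains an arbitrary harmonic function, which has no apparent reason to extend beyond $\Omega$.

To extend it we must let the streamlines leave the plane. A \emph{period annulus} over an interval $(\alpha,\beta)$ will be a triple $(S,z,H)$, where $S$ is a connected Riemann surface, $z:S\to\C$ is holomorphic and non-constant, and $H:S\to(\alpha,\beta)$ is a proper function without critical points such that $H-|z|^2$ is harmonic. Each level set $\gamma_h=\{H=h\}$ is a closed analytic curve. The \emph{period function} is
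\[
T(h)=\int_{\gamma_h}\frac{|z'(\zeta)|^2}{|\nabla H|}\,|d\zeta| .
\]
The integrand does not depend on the local coordinate $\zeta$, and $T$ is real analytic. If $S\subset\C$ and $z$ is the inclusion, then $H$ is a stream function with vorticity $4$ and $T(h)$ is the period of the streamline $\gamma_h$. We say that the annulus can be \emph{continued beyond} $\beta$ if it is the part $\{H<\beta\}$ of a period annulus over $(\alpha,\beta')$ with $\beta'>\beta$.

Two examples illustrate the definition. The closed streamlines of $H=|z|^2+2\Re z^3$ fill a punctured triangle with saddles at its vertices. There $T\to\infty$ and no continuation exists. For $z=\zeta+\zeta^2/2$ and $H=|z|^2-\Re\zeta$, the streamline $|\zeta|=1$ is a cardioid in the $z$-plane, and its cusp is no obstacle to continuation. Our first result says that the period function detects every obstacle.

\begin{thm}\label{cont}
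A period annulus over $(\alpha,\beta)$, with $\beta<\infty$, can be continued beyond $\beta$ if and only if its period function has an analytic extension to a neighborhood of $\beta$.
\end{thm}

This is a nonlinear relative of Pringsheim's theorem on power series with positive coefficients. It leads to a local form of the conjecture, in which neither a boundary nor a center is needed. By a closed streamline we mean a non-constant periodic orbit of~\eqref{flow}.

\begin{thm}[Yudovich's conjecture]\label{yud}
Let $\Omega\subset\R^2$ be open and connected and let $\Delta\psi$ be constant in $\Omega$. Assume that there is a closed streamline such that all the nearby streamlines have the same minimal period. Then $\psi$ is a quadratic polynomial with definite Hessian.

In particular, if $\Omega$ is bounded, $\psi\in C(\overline\Omega)$ vanishes on $\partial\Omega$, $\Delta\psi$ is a non-zero constant and the flow is isochronal, then $\Omega$ is the interior of an ellipse.
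\end{thm}

The contrast with potential systems is worth noting: there the isochronous centers depend on an arbitrary odd function~\cite{Urabe,OR}.

In Section~\ref{sec:2} we obtain formulas for the period function and use them to show that the outer boundary of the annulus is a curve of Gevrey class. In Section~\ref{sec:3} we pass from Gevrey regularity to analyticity and prove Theorem~\ref{cont}. In Section~\ref{sec:4} we continue an isochronous annulus to $h=\infty$ and deduce Theorem~\ref{yud} from its behavior there.

\section{Remarks on the outer boundary of a period annulus}\label{sec:2}

We write $\partial=\partial/\partial\zeta$ and $\db=\partial/\partial\bar\zeta$. The letters $c,C$ denote positive constants which may change from line to line.

Locally $H=|z|^2+F+\overline F$, where $F$ is holomorphic and unique up to an imaginary constant. For nearby points $a,b\in S$ we define, with the same branch of $F$ at both points,
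\[
\HH(a,b)=z(a)\overline{z(b)}+F(a)+\overline{F(b)} .
\]
Then $\HH(b,b)=H(b)$, and the derivative of $\HH$ in $a$ at $a=b$ is $\partial H(b)\neq0$. We orient $\gamma_h$ as the boundary of $\{H<h\}$ and parametrize it by a variable $y$ with $dy=|\partial H|\,|d\zeta|$. Thus $d\zeta/dy=i/\partial H$. Let $\Lambda(h)=\int_{\gamma_h}dy$ and $w=w_h=dz/dy$. The function $w$ is analytic and $\Lambda(h)$-periodic, and
\begin{equation}\label{basic}
\frac{dF}{dy}=i-\bar zw,\qquad \int_0^{\Lambda}|w|^2dy=2T,\qquad \Lambda'=2T .
\end{equation}
The last identity is the divergence theorem, because $2\Lambda$ is the flux of $\nabla H$ and $\Delta H=4|z'|^2$.

As is usual for polynomial Hamiltonians (see~\cite{Gav}), we first write the period as an integral on a complex level curve.

\begin{lema}\label{period}
Fix $h_1\in(\alpha,\beta)$. For $h$ near $h_1$ and $b$ near $\gamma_{h_1}$, let $a(h,b)$ be the solution of $\HH(a,b)=h$ close to $b$. Then
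\begin{equation}\label{T}
T(h)=\frac i2\int_{b\in\gamma_{h_1}}\partial_h\bigl[z(a(h,b))\bigr]\,d\overline{z(b)} .
\end{equation}
Moreover, if $w=w_{h_1}$ and $E(x,y)=\iint_{0<t'<t<1}w(y+tx)\overline{w(y+t'x)}\,dt'dt$, then for every $m\geq0$
\begin{equation}\label{Tm}
2i^mT^{(m)}(h_1)=\sum_{k=0}^m\frac{(-i)^k(m+k)!}{k!\,(m-k)!}\;\partial_x^{m-k}\Big|_{x=0}\int_0^{\Lambda}w(y+x)\overline{w(y)}\,E(x,y)^k\,dy .
\end{equation}
\end{lema}

\begin{proof}
The $1$-form in~\eqref{T} is antiholomorphic in $b$, hence closed, so $\gamma_{h_1}$ can be replaced by $\gamma_h$. On that curve $a(h,b)=b$ and the form equals $-i|w_h|^2dy$. This proves~\eqref{T}.

Let $a,b\in\gamma_{h_1}$ have parameters $y+x$ and $y$. The first identity in~\eqref{basic} gives
\[
\HH(a,b)-h_1=ix-x^2E=ix(1+ixE).
\]
After continuing analytically in $x$ and changing variables in Cauchy's formula, we find that the coefficient of $(h-h_1)^m$ in $\partial_h[z(a(h,b))]$ is the residue at $x=0$ of $w(y+x)(ix)^{-m-1}(1+ixE)^{-m-1}$. The binomial series gives~\eqref{Tm}.
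\end{proof}

\emph{In the rest of this section $\beta<\infty$ and $T$ is holomorphic in a disc centered at $\beta$.} All the estimates are uniform for $h$ close to $\beta$. By~\eqref{basic} we have $c\leq\Lambda(h)\leq C$. The next lemma prevents the period from concentrating on short arcs.

\begin{lema}\label{hardy}
The surface $S$ can be identified with a ring $\{\varrho_0<|\zeta|<1\}$ so that $H\to\beta$ as $|\zeta|\to1$. The functions $z$, $\nabla H$ and the local branches of $F$ extend continuously to the unit circle, where the radial derivative of $H$ is positive. The functions $|w_h|^2$ are uniformly integrable as $h\to\beta$.
\end{lema}

\begin{proof}
Since $S$ is diffeomorphic to a cylinder, it is a ring $\{\varrho_0<|\zeta|<\varrho_1\}$ with $H\to\beta$ as $|\zeta|\to\varrho_1$. Fix $\alpha_1\in(\alpha,\beta)$ and let $U=\max(H,\alpha_1)$, extended by $\alpha_1$ to the hole. This function is subharmonic, bounded and non-constant. Hence $\varrho_1<\infty$, and we take $\varrho_1=1$. The measure $\mu=\Delta U$ has finite mass $2\Lambda(\beta^-)$ and equals $4|z'|^2dA$ near the unit circle. The function $U-\beta$ is its Green potential.

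Let $\mathcal A$ be the class of functions which are holomorphic in some ring $\{\varrho<|\zeta|<1\}$ and have bounded $L^2$ means on circles as $|\zeta|\to1$. Each of them is the sum of a function in the Hardy space $H^2$ and a function holomorphic across the unit circle. For $g\in\mathcal A$,
\begin{equation}\label{carleson}
\sup_{|a|\leq1}\int_{\tau<|\zeta|<1}\frac{|g(\zeta)|^2}{|\zeta-a|}\,dA\longrightarrow0\quad\text{as }\tau\to1 .
\end{equation}
Indeed, $dA/|\zeta-a|$ gives mass at most $2\pi\rho$ to any disc of radius $\rho$. By Carleson's theorem~\cite[Ch.~9]{Duren}, $H^2$ embeds in the corresponding $L^2$ space with a constant independent of $a$. Since~\eqref{carleson} is clear for bounded $g$, it follows in general from the density of polynomials in $H^2$.

Let $\Theta_h$ be the Riemann map from the unit disc onto $D_h=\{U<h\}$ with $\Theta_h(0)=0$ and $\Theta_h'(0)>0$. It is analytic on the closed disc, and both $\Theta_h$ and its inverse tend to the identity locally uniformly as $h\to\beta$. Let $P(\zeta,\theta)=(1-|\zeta|^2)/|\zeta-e^{i\theta}|^2$ and denote the Poisson integral by $P[\,\cdot\,]$. Put
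\[
\sigma_h(\theta)=\frac1{2\pi}\int_{D_h}P(\Theta_h^{-1}(\zeta),\theta)\,d\mu(\zeta),\qquad
\sigma(\theta)=\frac1{2\pi}\int P(\zeta,\theta)\,d\mu(\zeta).
\]
By Green's formula, $\sigma_h$ is the radial derivative of $U\circ\Theta_h$ on the unit circle. We have $\sigma_h,\sigma\geq c$ and $\sigma\in L^1$. Also $P[\sigma_h]\to P[\sigma]$ pointwise, by dominated convergence with respect to $\mu$.

Let $O_h$ be the outer function with $|O_h|^2=\sigma_h$ on the circle, so that $c\leq|O_h|^2\leq P[\sigma_h]$ in the disc. The functions $g_h=(z\circ\Theta_h)'/O_h$ are holomorphic on a fixed ring $\{\varrho\leq|\zeta|\leq1\}$. They are uniformly bounded on its inner circle, and $\int_0^{2\pi}|g_h(e^{i\theta})|^2d\theta=T(h)$. So their $L^2$ means are uniformly bounded, and a subsequence converges locally uniformly to some $g\in\mathcal A$ with
\begin{equation}\label{zg}
|z'|^2\leq|g|^2P[\sigma].
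\end{equation}
Inserting this in the definition of $\sigma$ we obtain, for $\tau$ close to $1$,
\[
\sigma\leq C_\tau+K\sigma,\qquad Kf(\theta):=\frac2\pi\int_{\tau<|\zeta|<1}P(\zeta,\theta)\,|g|^2P[f]\,dA .
\]
The operator $K$ has a non-negative symmetric kernel. As $P(\zeta,\theta)\leq2/|\zeta-e^{i\theta}|$, by~\eqref{carleson} we can fix $\tau$ so that $K1\leq\frac12$. Then $K$ has norm at most $\frac12$ on $L^\infty$ and on $L^1$. Iteration gives $\sigma\leq2C_\tau+K^n\sigma$ for all $n$, so $\sigma\in L^\infty$. By~\eqref{zg}, $z'\in\mathcal A$. In particular $z$ is continuous up to the circle.

The gradient in $a$ of the Green function of the disc is bounded by $C/|\zeta-a|$. By~\eqref{carleson} with $g=z'$, the part of $\mu$ in $\{|\zeta|>\tau\}$ makes a contribution to $\nabla U$ which tends to zero uniformly as $\tau\to1$. Thus $\nabla H$ is continuous up to the circle, where its radial component is $\sigma\geq c$. It follows that $F'=\partial H-\bar zz'\in\mathcal A$, so $F$ is continuous as well. Finally, for $h$ near $\beta$ the curve $\gamma_h$ is a graph over the angle $\theta$ with bounded slope, and $c\leq dy/d\theta\leq C$. On it $|w_h|=|z'|/|\partial H|$ is bounded by a multiple of the radial maximal function of $z'$, which belongs to $L^2$ by the Hardy--Littlewood theorem~\cite[Ch.~1]{Duren}.
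\end{proof}

Now we use the identities~\eqref{Tm} in the way one uses the conservation laws of a dispersive equation. We add them up in a Gevrey norm, in the spirit of~\cite{FT}.

\begin{lema}\label{gevrey}
The Fourier coefficients of $w_h=\sum_n\widehat w_ne^{2\pi iny/\Lambda(h)}$ satisfy $|\widehat w_n|\leq Ce^{-c\sqrt{|n|}}$.
\end{lema}

\begin{proof}
For $m=2$ the identity~\eqref{Tm} gives $\int|w'|^2\leq C+C\int|w|^3|w'|+C\int|w|^6$, and so
\[
\int|w'|^2\leq C+C\int|w|^6 .
\]
Given $\eta>0$, Lemma~\ref{hardy} allows us to divide $[0,\Lambda]$ into a fixed number of equal intervals $J$ with $\int_J|w|^2\leq\eta$. Then $\sup_J|w|^2\leq\eta/|J|+2\sqrt\eta\,\|w'\|_{L^2(J)}$ and $\int_J|w|^6\leq2\eta^3/|J|^2+8\eta^2\int_J|w'|^2$. Taking $\eta$ small we conclude that $\int(|w|^2+|w'|^2)\leq C$.

Put $B_n=|\widehat w_n|+|\widehat w_{-n}|$ and expand the $2k+2$ factors of the $k$-th term of~\eqref{Tm} in Fourier series. Only frequencies with $n_1+\dots+n_{2k+2}=0$ survive the integration in $y$. Each derivative in $x$ produces a factor $(2\pi i/\Lambda)\sum t_ln_l$ with $t_l\in[0,1]$. We have $|\sum t_ln_l|\leq p$, where $p$ denotes the sum of the positive $n_l$. Isolating the term $k=0$ and using Cauchy's estimates for $T$, we get for even $m$
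\begin{equation}\label{moments}
\sum_n|\widehat w_n|^2n^m\leq C^{m+1}m!+\sum_{k=1}^m\frac{C^k(m+k)!}{k!\,(m-k)!}\sum_{n_1+\dots+n_{2k+2}=0}B_{n_1}\cdots B_{n_{2k+2}}\,p^{m-k}.
\end{equation}

For $x\geq0$ let $G(x)=\sum_{j\geq0}x^j/(j!)^2$. Then $G(x+x')\leq G(x)G(x')$ and $G(x)\geq\cosh\sqrt x$. Each odd term of the series is at most the sum of its two neighbors, so $G$ is at most three times its even part. For $\epsilon\in[0,1]$ define
\[
Y(\epsilon)^2=\sum_nB_n^2\,(1+|n|)^2G(\epsilon|n|).
\]
This is finite and continuous in $\epsilon$ because $w$ is analytic. Multiply~\eqref{moments} by $\epsilon^{m-2}/((m-2)!)^2$ and add over even $m\geq4$. With $j=m-k$, the inequality $(m+k)!\,j!\leq4^k(m!)^2$ shows that
\[
\frac{(m+k)!\,\epsilon^{m-2}p^j}{j!\,((m-2)!)^2}\leq
\begin{cases}
C^k\epsilon\,p^2\,(\epsilon p)^{j-2}/((j-2)!)^2&\text{if }j\geq2,\\
C^k\epsilon\,(1+p)&\text{if }j\leq1 .
\end{cases}
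\]
Therefore
\[
Y^2\leq C+\epsilon\sum_{k\geq1}\frac{C^k}{k!}\sum_{n_1+\dots+n_{2k+2}=0}B_{n_1}\cdots B_{n_{2k+2}}(1+p)^2G(\epsilon p).
\]
Since $\sum B_nG(\epsilon|n|)^{1/2}\leq CY$, Young's inequality shows that the $l$-fold convolution of $(B_n)$ has norm at most $(CY)^l$ in the weighted $\ell^2$ space defining $Y$. In the inner sum we separate the positive indices from the others, which can be done in $2^{2k+2}$ ways, and apply the Cauchy--Schwarz inequality in $p$. The inner sum is then at most $(CY)^{2k+2}$. Thus
\[
Y^2\leq C_0+C\epsilon\,Y^2e^{CY^2}\quad\text{for }\epsilon\in[0,1],
\]
with constants independent of $h$. Hence $Y^2$ cannot reach the value $2C_0$ on an interval $[0,\epsilon_0]$ independent of $h$. So $Y(\epsilon_0)^2\leq2C_0$, and the lemma follows.
\end{proof}

For any $z_0\in\C$ the triple $(S,z-z_0,H)$ is a period annulus with the same $T$ and $w$, in which $F$ is replaced by $F+\bar z_0z-|z_0|^2/2$. We use this freedom to describe the outer boundary.

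\begin{cor}\label{collar}
After such a translation, the outer end of $S$ can be identified with one side of a smooth closed curve $\Gamma$ in the interior of a compact annular Riemann surface $\Sigma$, so that:
\begin{enumerate}
\item[(i)] $F$ extends to a holomorphic local coordinate $\zeta$ on $\Sigma$, defined up to imaginary constants.
\item[(ii)] $z$ extends to a function $u_0\in C^\infty(\Sigma)$. The function $H_0=|u_0|^2+2\Re\zeta$ has no critical points, and $\Gamma=\{H_0=\beta\}$.
\item[(iii)] $\db u_0=0$ on $\{H_0\leq\beta\}$, and $|\nabla^k\db u_0|\leq C_ke^{-c/(H_0-\beta)}$ on $\{H_0>\beta\}$ for every $k$.
\end{enumerate}
\end{cor}

\begin{proof}
Let $z_h(y)$, $F_h(y)$ be the restrictions of $z$, $F$ to $\gamma_h$, with $y=0$ on a fixed radius of the ring in Lemma~\ref{hardy}. By Lemmas~\ref{hardy} and~\ref{gevrey} they converge with all their derivatives to functions $z_\beta$, $F_\beta$. The periodic functions $z_\beta$ and $F_\beta'=i-\bar z_\beta z_\beta'$ have Fourier coefficients of size $O(e^{-c\sqrt{|n|}})$. We choose $\bar z_0$ outside the null set $\{\bar z_\beta-i/z_\beta':z_\beta'\neq0\}$. After the translation $F_\beta'$ has no zeros.

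Write $\Lambda=\Lambda(\beta^-)$ and let $\chi\in C_c^\infty(-1,1)$ equal $1$ near $0$. A periodic function $g$ whose Fourier coefficients have the above decay has the almost analytic extension (see~\cite{Dyn} for this technique)
\[
\widetilde g(y,t)=\sum_n\widehat g_n\,e^{2\pi in(y-it)/\Lambda}\,\chi\bigl(Lt\sqrt{|n|}\bigr).
\]
If $L$ is large, this series converges with all its derivatives. Only terms with $\sqrt{|n|}\geq c/|t|$ contribute to $(\partial_t+i\partial_y)\widetilde g$, which is therefore $O(e^{-c/|t|})$ with all its derivatives. We extend $z_\beta$ and $F_\beta$ in this way, continuing the linear part of $F_\beta$ holomorphically in $y-it$. For small $\eta$, the function $\zeta=\widetilde F_\beta$ is a local diffeomorphism on $\Sigma=(\R/\Lambda\Z)\times[-\eta,\eta]$, and we use it to define the complex structure. Let $\Gamma=\{t=0\}$. From $d\zeta\wedge d\widetilde z_\beta=\db\widetilde z_\beta\,d\zeta\wedge d\bar\zeta$ we see that $\db\widetilde z_\beta=O(e^{-c/|t|})$ with all its derivatives.

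For $h$ near $\beta$, send the point of $\gamma_h$ with parameter $y\Lambda(h)/\Lambda$ to the point near $(y,0)$ where $\zeta$ takes the same value as $F$. This is well defined because $\int_{\gamma_h}dF$ does not depend on $h$. The map is locally biholomorphic. It takes $\gamma_h$ diffeomorphically onto a graph $t=t_h(y)$, with $t_h\to0$ in $C^1$. Since it is a local diffeomorphism, $\partial_ht_h$ never vanishes. Hence it identifies the end of $S$ with a one-sided neighborhood of $\Gamma$.

On that side all the derivatives $d^kz/d\zeta^k=((F_h')^{-1}\partial_y)^kz_h$ are bounded, so $z$ is smooth up to $\Gamma$. The functions $z$ and $\widetilde z_\beta$ agree on $\Gamma$ and satisfy the Cauchy--Riemann equation there to infinite order, so they have the same jets. We let $u_0=z$ on that side and $u_0=\widetilde z_\beta$ on the other. On $\Gamma$ we have $H_0=\beta$ and $\partial H_0=i/F_\beta'\neq0$. It only remains to decrease $\eta$.
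\end{proof}

\section{Proof of Theorem~\ref{cont}}\label{sec:3}

If the annulus can be continued, the period function of the continuation extends $T$. For the converse we normalize $\beta=0$ and work on the surface $\Sigma$ of Corollary~\ref{collar}, with the flat metric $|d\zeta|$. For a function $u$ on $\Sigma$ we write $H_u=|u|^2+2\Re\zeta$. We will correct $u_0$ infinitely many times, making $\db u$ smaller at each step on a neighborhood of $\Gamma$ which does not shrink to $\Gamma$.

Let $r>0$ be small and define
\[
q(h)=(h-r)^2,\qquad N_j=j^{3/2}r^{-2}\quad\text{for }j\geq j_0:=\lceil r^{-1/3}\rceil .
\]
We consider functions $u\in C^\infty(\Sigma)$ and numbers $s$ such that
\begin{equation}\label{close}
\|u-u_0\|_{C^3}\leq r^2,\qquad u=u_0\ \text{ on }\{H_0\leq-5r\},\qquad r^2/16\leq s\leq r^2/4 .
\end{equation}
We say that $u$ is of \emph{type} $(N,s)$ if
\[
|\nabla^k\db u|^2\leq e^{-N(q(H_u)-s)}\quad\text{on }\{H_u\leq r-\sqrt s\},\qquad k=0,1,2,3 .
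\]

\begin{lema}\label{step}
There is a constant $C_*$ with the following property for all sufficiently small $r$ and all $j\geq j_0$. Let $M=N_j$, $N=N_{j+1}$, and let $u$ be of type $(M,s)$ and satisfy~\eqref{close}. Then there is $u^+\in C^\infty(\Sigma)$ of type $(N,s^+)$, where $s^+=s+C_*N^{-1}\log N$, such that $\|u^+-u\|_{C^3}\leq1/N$ and $u^+=u_0$ on $\{H_0\leq-5r\}$.
\end{lema}

Let us first deduce the theorem. On $\{0<H_0<r\}$ we have $|\nabla^k\db u_0|\leq Ce^{-c/r}$ and $N_{j_0}q(H_0)\leq2r^{-1/2}$. So $u_0$ is of type $(N_{j_0},r^2/16)$ if $r$ is small. Since $r^{-2}\leq j^6$ for $j\geq j_0$,
\[
\sum_{j\geq j_0}\frac{\log N_j}{N_j}\leq Cr^2\sum_{j\geq j_0}\frac{\log j}{j^{3/2}}=o(r^2).
\]
Hence, for small $r$, the lemma can be applied indefinitely without violating~\eqref{close}. The resulting functions converge in $C^3$ to some $u_\infty$. On $\{H_0<r/4\}$ each of them satisfies $H_u<r/3$ and $q(H_u)-s\geq r^2/6$, so $u_\infty$ is holomorphic there. It equals $z$ on $\{H_0\leq-5r\}$, and therefore on $\{H_0<0\}$. The function $H_{u_\infty}$ extends $H$ and has no critical points. Attaching to $S$ the set $\{0\leq H_{u_\infty}<r/8\}$ gives the required continuation.

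\medskip
The rest of the section is the proof of Lemma~\ref{step}. The constants $c,C$ are independent of $r$, $j$, $u$ and $s$. The symbol $o(\cdot)$ refers to $r\to0$ and is uniform in $j$, $u$ and $s$. We introduce the lengths $\delta=N^{-1/2}\log N$ and $\ell=r^{3/4}$. The definition of $N_j$ gives
\begin{equation}\label{scales}
\begin{gathered}
M\leq N\leq2M,\qquad (N-M)r=o(\sqrt N),\qquad r^{-1}\leq N^{2/5},\\
Nr^2\geq N^{1/5},\qquad N\ell^2\geq N^{2/5},\qquad \delta=o(r).
\end{gathered}
\end{equation}
From now on $H=H_u$, so that $\|H-H_0\|_{C^3}\leq Cr^2$. Put $f_0=\db u$ and
\[
R=\{-7r<H<r-\sqrt s\},\qquad W=N(q(H)-s),\qquad W_0=M(q(H)-s).
\]
The boundary of $R$ is $\gamma_+-\gamma_-$, where $\gamma_-=\{H=-7r\}=\{H_0=-7r\}$. We have $0\leq W\leq CNr^2$ on $R$ and $W=0$ on $\gamma_+$. The norm of $L^2(R,e^WdA)$ is denoted by $\|\cdot\|$. On $R$,
\begin{equation}\label{levi}
c\leq\partial\db(q\circ H)=2|\partial H|^2+2(H-r)\,\partial\db H\leq C .
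\end{equation}

We will use the Carleman--H\"ormander inequality~\cite{Hor}: for real $V\in C^{1,1}(\overline R)$ and $v$ in the Sobolev space $H^1_0(R)$,
\begin{equation}\label{carleman}
\int_R(\partial\db V)\,|v|^2e^V\leq\int_R|\db v|^2e^V .
\end{equation}
It follows from the identity $D^*D-DD^*=\partial\db V$ for $D=\db-\frac12\db V$. Let $v\in H_0^1(R)$ minimize $\|f_0-\db v\|$ and put $f=f_0-\db v$. Then $f$ is orthogonal to $\db H_0^1(R)$, and by Weyl's lemma
\[
g:=\overline f\,e^W\quad\text{is holomorphic in }R .
\]
In particular $f$ and $v$ are smooth in $R$. Up to cut-offs, $u^+$ will be $u-v$. The main point is to prove $\|f\|\leq N^C$, although the available bound for $\|f_0\|$ is much larger. We proceed in four steps.

The first step is an estimate of Agmon type~\cite{Agmon}. Let $\varphi=(W-W_0)\min\{1,(H+7r)/r\}$. This function vanishes on $\partial R$, and $\varphi=W-W_0$ on the support of $f_0$. By~\eqref{scales} and the assumption on $u$,
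\begin{equation}\label{phi}
0\leq\varphi\leq W_0\leq W-\varphi,\qquad|\nabla\varphi|=o(\sqrt N),\qquad|f_0|^2\leq e^{-W+\varphi}\quad\text{on }R .
\end{equation}

\begin{claim}\label{c1}
$\|ve^{-\varphi/2}\|+\|fe^{-\varphi/2}\|+\|vf_0\|\leq C$.
\end{claim}

Let $v_1=ve^{-\varphi/2}$. By~\eqref{levi} and~\eqref{carleman} we have $cN\|v_1\|^2\leq\|\db v_1\|^2$, so $\|v_1\db\varphi\|\leq\|\db v_1\|$. The real part of the relation $\langle f,\db(ve^{-\varphi})\rangle=0$ reads
\[
\|\db v_1\|^2-\tfrac14\|v_1\db\varphi\|^2=\Re\bigl\langle f_0e^{-\varphi/2},\,\db v_1-\tfrac12v_1\db\varphi\bigr\rangle .
\]
Thus $\|\db v_1\|\leq2\|f_0e^{-\varphi/2}\|\leq C$, which gives the first two bounds. The third follows from $|f_0|^2\leq e^{-\varphi}$. This proves the first claim.

\medskip
For nearby points $a,b\in\Sigma$ we write $t=\zeta(a)-\zeta(b)$ and
\[
\HH(a,b)=u(a)\overline{u(b)}+\zeta(a)+\overline{\zeta(b)},
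\]
using the same branch of $\zeta$ at both points. Note that
\begin{equation}\label{real}
2\Re\HH(a,b)=H(a)+H(b)-|u(a)-u(b)|^2 .
\end{equation}
Consider the entire function $\Phi(h)=e^{N(q(h)-s)}$. For $a,b\in\overline R$ with $|t|\leq\ell$, and $k\leq4$,
\begin{equation}\label{kernel}
|\Phi^{(k)}(\HH(a,b))|\leq C(Nr)^k\exp\Bigl(\frac{W(a)+W(b)}2-cN|t|^2\Bigr).
\end{equation}
To see this, observe that~\eqref{real} gives
\[
\Re q(\HH)=\frac{q(H(a))+q(H(b))}2-\frac{(H(a)-H(b))^2}4-(\Im\HH)^2+o(1)|t|^2 .
\]
Here $\frac12(H(a)-H(b))=\Re(\partial H(b)t)+o(1)|t|$ and, since $|f_0|\leq Cr$ on $R$ by~\eqref{close}, also $\Im\HH=\Im(\partial H(b)t)+o(1)|t|$. This proves the case $k=0$. For the other cases we use $|\Phi^{(k)}/\Phi|(\HH)\leq C(Nr)^k(1+\sqrt N|t|)^k$ and decrease $c$.

Let $\kappa(a,b)$ be a fixed smooth cut-off function of $|t|/\ell$, equal to $1$ for $|t|\leq\ell/2$ and to $0$ for $|t|\geq\ell$. It is extended by zero away from the diagonal. We define the Hermitian form
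\[
Q(f_1,f_2)=\iint_{R\times R}\kappa(a,b)\,\Phi''(\HH(a,b))\,f_1(a)\overline{f_2(b)}\,dA(a)\,dA(b).
\]
By~\eqref{kernel} and Schur's test, $|Q(f_1,f_2)|\leq N^C\|f_1\|\|f_2\|$. The same is true with $\Phi'''$ or $\Phi^{(4)}$ in place of $\Phi''$. In the integrations by parts below, the terms containing a derivative of $\kappa$ have kernels of size at most $N^Ce^{CNr^2-cN\ell^2}=o(1)$. The functions $f_0,f,v$ have bounded unweighted $L^2$ norms by Claim~\ref{c1}, so these terms are $O(1)$.

The next step uses the analyticity of the period function.

\begin{claim}\label{c2}
$|Q(f_0,f_0)|\leq N^C$ and $|Q(f,f)|\leq N^C(1+\|f\|)$.
\end{claim}

For cycles $\gamma,\gamma'$ in $\overline R$ put
\[
I(\gamma,\gamma')=\int_{b\in\gamma'}\Bigl(\int_{a\in\gamma}\kappa\,\Phi(\HH)\,du(a)\Bigr)d\overline{u(b)} .
\]
Since $d_a\HH=\overline{u(b)}\,du+d\zeta$ and $d_b\HH=u(a)\,d\bar u+d\bar\zeta$, we have the exact identities
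\[
d_a\bigl(\Phi(\HH)\,du\bigr)=-2i\,\Phi'(\HH)f_0(a)\,dA(a),\qquad
d_b\bigl(\Phi'(\HH)\,d\bar u\bigr)=2i\,\Phi''(\HH)\overline{f_0(b)}\,dA(b).
\]
Stokes' theorem in each variable gives
\[
4Q(f_0,f_0)+O(1)=I(\partial R,\partial R)=I(\gamma_-,\gamma_-)+I(\partial R,\gamma_+)+I(\gamma_+,\partial R)-I(\gamma_+,\gamma_+).
\]
The last term is bounded because $W=0$ on $\gamma_+$. The two middle terms are complex conjugates. By Stokes' theorem in $a$, \eqref{phi} and~\eqref{kernel},
\[
|I(\partial R,\gamma_+)|\leq C+CNr\int_{b\in\gamma_+}\int_{a\in R}\kappa\,e^{\varphi(a)/2-cN|t|^2}\leq N^C,
\]
since $\varphi(a)\leq\sqrt N|t|$ when $b\in\gamma_+$.

It remains to bound $I(\gamma_-,\gamma_-)$. This integral only involves $u_0$, so in estimating it we replace $u$ by $u_0$ in the definition of $\HH$. Let $h_1=-7r$ and $b\in\gamma_-$. The map $a\mapsto\HH(a,b)$ has a smooth local inverse $a(h,b)$ on a disc $|h-h_1|\leq c$, with uniformly bounded derivative. It takes the arc $\{a\in\gamma_-:|t|\leq\ell\}$ to a path on which $|\Re h-h_1|\leq C\ell^2$ and $c|t|\leq|\Im h|\leq C|t|$. This path lies in a rectangle
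\[
\Pi=\{|\Re h-h_1|<r,\ |\Im h|<C\ell\}.
\]
For $h\in\Pi$, the identity~\eqref{real} gives $H_0(a(h,b))\leq-5r+C\ell^2<0$. Hence $u_0(a(h,b))$ is holomorphic in $h\in\Pi$. For small $r$ the function $T$ is holomorphic in $\Pi$ too, so~\eqref{T} holds throughout $\Pi$.

In the inner integral of $I(\gamma_-,\gamma_-)$ we use the variable $h=\HH(a,b)$, remove $\kappa$, and deform the path to the segment $[h_1-i\ell,h_1+i\ell]$. The errors come from points with $|\Im h|\geq c\ell$, where $|\Phi|\leq e^{CNr^2-cN\ell^2}\leq1$. By~\eqref{T},
\[
I(\gamma_-,\gamma_-)=-2i\int_{h_1-i\ell}^{h_1+i\ell}\Phi(h)T(h)\,dh+O(1).
\]
As $T$ is holomorphic in a fixed disc around $0$, the segment can be replaced by the other three sides of the rectangle with vertices $h_1\pm i\ell$, $r\pm i\ell$. On these sides $|\Phi|\leq1$. So $I(\gamma_-,\gamma_-)=O(1)$, and the first inequality is proved.

For the second one we write
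\[
Q(f_0,f_0)=Q(f,f)+2\Re Q(\db v,f)+Q(\db v,\db v)
\]
and integrate by parts, using $v\in H^1_0(R)$ and
\[
\db_a\Phi''(\HH)=f_0(a)\overline{u(b)}\,\Phi'''(\HH),\qquad
\partial_b\db_a\Phi''(\HH)=f_0(a)\overline{f_0(b)}\bigl(\Phi'''(\HH)+u(a)\overline{u(b)}\,\Phi^{(4)}(\HH)\bigr).
\]
We obtain $|Q(\db v,f)|\leq C+N^C\|vf_0\|\|f\|$ and $|Q(\db v,\db v)|\leq C+N^C\|vf_0\|^2$. The second claim now follows from Claim~\ref{c1}.

\begin{claim}\label{c3}
$\|f\|\leq N^C$.
\end{claim}

The reason is that $\Phi''(\HH)$ is, up to a positive factor, an approximate Bergman kernel for the weight $e^{-W}$. The computation is of the kind used in~\cite{BBS}. Let $R'=\{b\in R:\dist(b,\partial R)>\delta\}$ and split $f=f'+f''$ with $f'=f\,1_{R'}$. On $R\setminus R'$ we have $\varphi\leq\log N$, so $\|f''\|\leq C\sqrt N$ by Claim~\ref{c1}. Claim~\ref{c2} then gives
\begin{equation}\label{upper}
|Q(f,f')|\leq N^C(1+\|f\|).
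\end{equation}

Fix $b\in R'$. Since $W_0(b)\geq cNr\delta\geq cN^{1/10}$, the number $\epsilon_b=|f_0(b)|+|\nabla f_0(b)|$ is at most $1/N$. We expand $u$ to second order at $b$ in the identity
\[
q(H(a))-q(\HH)=\bigl(u(a)\overline{(u(a)-u(b))}+\bar t\,\bigr)\bigl(H(a)+\HH-2r\bigr).
\]
The result is
\[
q(H(a))-q(\HH(a,b))=d_1\bar t+d_2\bar t^{\,2}+\lambda|t|^2+O(\epsilon_b|t|+|t|^3),
\]
with coefficients depending on $b$. We may take $\lambda=\partial\db(q\circ H)(b)\in[c,C]$, because $\partial_a\db_a\,q(\HH)=O(\epsilon_b)$ at $a=b$. For $|t|\leq\delta$ the remainder is $o(1/N)$. Next, $\Phi''=A\Phi$ with $A(h)=2N+4N^2(h-r)^2$. Since $|H(b)-r|\geq r/4$ and $\delta=o(r)$, we have $A(\HH)=(1+o(1))A(H(b))$ for $|t|\leq\delta$. Recalling that $f=\bar ge^{-W}$, we find on this disc
\[
\Phi''(\HH(a,b))f(a)=(1+o(1))\,A(H(b))\,e^{-N\lambda|t|^2}\Bigl[\,\overline{g(a)}\,e^{-N(d_1\bar t+d_2\bar t^{\,2})}\Bigr].
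\]
The bracket is antiholomorphic in $a$. By the mean value property, the right-hand side without the factor $1+o(1)$ has integral $m(b)\overline{g(b)}=m(b)f(b)e^{W(b)}$ over the disc, where
\[
m(b)=\frac{\pi A(H(b))}{N\lambda}\bigl(1-e^{-N\lambda\delta^2}\bigr)\geq cNr^2 .
\]
We estimate the relative error $o(1)$ and the region $|t|>\delta$ by~\eqref{kernel}, using $N\delta^2\to\infty$. Together they contribute to $\int_R\kappa\,\Phi''(\HH)f(a)\,dA(a)$ at most
\[
o(1)\,N^2r^2\int_R\kappa\,e^{(W(a)+W(b))/2-cN|t|^2}|f(a)|\,dA(a).
\]
Multiplying by $\overline{f(b)}$, integrating over $R'$ and applying Schur's test, we arrive at
\[
\Re Q(f,f')\geq Nr^2\bigl(c\|f'\|^2-o(1)\|f\|^2\bigr).
\]
Since $\|f'\|^2\geq\|f\|^2-CN$ and $Nr^2\geq1$, this and~\eqref{upper} give $\|f\|^2\leq N^C(1+\|f\|)$. The third claim is proved.

\begin{claim}\label{c4}
Let $U=u-v-u_0$ and $Z=\{-5r\leq H_0\leq-9r/2\}$. For $k\leq3$, at the points of $R$ whose distance to $\partial R$ exceeds $1/N$,
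\[
|\nabla^kf|\leq N^Ce^{-W/2},\qquad|\nabla^kv|\leq N^Ce^{-W_0/2}.
\]
Moreover $|\nabla^kU|\leq N^Ce^{-W/2}$ on $Z$.
\end{claim}

On a disc of radius $1/N$ the functions $W$ and $W_0$ have bounded oscillation. By Claim~\ref{c3} and Cauchy's estimates, $|\nabla^kg|\leq N^Ce^{W/2}$ on the concentric disc of half the radius. As $\|W\|_{C^3}\leq CN$, this gives the bound for $f=\bar ge^{-W}$ on that disc. The bound for $v$ follows from Claim~\ref{c1}, the equation $\db v=f_0-f$, and a rescaling of the interior estimate
\begin{equation}\label{interior}
\|v\|_{C^3(|\zeta|<1/2)}\leq C\bigl(\|v\|_{L^2(|\zeta|<1)}+\|\db v\|_{C^3(|\zeta|<1)}\bigr).
\end{equation}

To treat $U$, let $\chi$ be a cut-off equal to $1$ for $H\leq-r$ and to $0$ for $H\geq-r/2$, with $|\nabla\chi|\leq C/r$. Then $\chi U\in H_0^1(R)$. Since $u_0$ is holomorphic on the support of $\chi$, we have $\db(\chi U)=\chi f+U\db\chi$. The weight
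\[
V=W-\tfrac N2\max(H+4r,0)^2
\]
satisfies $\partial\db V\geq cN$ and $V\leq W$, and it is negative for $-r\leq H\leq0$. By~\eqref{carleman},
\[
\int_{R\cap\{H<-4r\}}|U|^2e^W\leq C\|f\|^2+Cr^{-2}\int_R|U|^2\leq N^C .
\]
Now~\eqref{interior} and $\db U=f$ give the bound on $Z$. This proves the last claim.

\medskip
We can now define $u^+$. Let $\vartheta$ be a smooth function equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$. Put $\chi_-=\vartheta(2H_0/r+10)$. For a constant $C_1\geq1$, put $\chi_+=\vartheta(W-C_1\log N)$ on $R$ and $\chi_+=0$ outside $R$. The function
\[
u^+=u_0+\chi_-\,(u-\chi_+v-u_0)
\]
is smooth on $\Sigma$ and equals $u_0$ on $\{H_0\leq-5r\}$. We have
\[
u^+-u=-\chi_-\chi_+v-(1-\chi_-)(u-u_0).
\]
On the support of the first term the distance to $\partial R$ exceeds $1/N$, and $W_0\geq\frac12C_1\log N$. By Claim~\ref{c4} its $C^3$ norm is at most $N^{C-C_1/4}$, with $C$ independent of $C_1$. The second term is supported in $Z$, where $u-u_0=U+v$ and $W\geq W_0\geq cN^{1/5}$. Its $C^3$ norm is at most $N^Ce^{-cN^{1/5}}$. We fix $C_1$ large and then take $r$ small, obtaining $\|u^+-u\|_{C^3}\leq1/N$.

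Finally, consider a point with $H_{u^+}\leq r-\sqrt{s^+}$. If $H_0\leq-5r$ there, $\db u^+$ vanishes with all its derivatives. Otherwise, since $|H_{u^+}-H|\leq C/N$, we have $H<r$ and
\[
W\geq N(q(H_{u^+})-s^+)+C_*\log N-1 .
\]
If $C_*\geq C_1+1$, the point lies in $R$ and $\chi_+=1$ near it. There $\db u^+=\chi_-f+U\db\chi_-$, and Claim~\ref{c4} gives
\[
|\nabla^k\db u^+|^2\leq N^Ce^{-W}\leq e^{-N(q(H_{u^+})-s^+)},\qquad k\leq3,
\]
provided also $C_*\geq C+1$. So $u^+$ is of type $(N,s^+)$. This completes the proofs of Lemma~\ref{step} and Theorem~\ref{cont}. \qed

\section{Proof of Theorem~\ref{yud}}\label{sec:4}

We first rule out $\Delta\psi=0$. In that case $\psi$ and its harmonic conjugate give a coordinate $\zeta=\psi+i\psi^*$, which identifies a neighborhood of the closed streamline with a cylinder of some circumference $L$. Since $z=x+iy$ is single-valued, $dz/d\zeta=\sum_{n\neq0}c_ne^{2\pi n\zeta/L}$. The period of the streamline $\psi=h$ is then $L\sum|c_n|^2e^{4\pi nh/L}$. This is strictly convex in $h$, contrary to the assumption.

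So $\omega=\Delta\psi\neq0$. With $H=4\psi/\omega$, the streamlines near the given one form a period annulus with constant period function.

Any two continuations of this annulus agree over their common interval. Indeed, the vector field $\nabla H/|\nabla H|^2$ is real analytic and does not depend on the local coordinate. Its flow defines a real analytic diffeomorphism between the two continuations which is the identity on the original annulus. By analyticity this diffeomorphism is holomorphic and preserves $z$. Hence the union of all the continuations is a period annulus $(S,z,H)$, over some interval $(\alpha,\beta)$, which cannot be continued further. As in~\cite{OR}, its period function is analytic and therefore constant on the whole interval. Theorem~\ref{cont} implies that $\beta=\infty$. It remains to study the annulus at infinity, which we do in two steps.

\begin{claim}\label{c5}
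The outer end of $S$ is a punctured disc, and $z$ has a pole of some order $d\geq1$ at the puncture. After adding constants to $z$ and $H$, near the puncture
\begin{equation}\label{puiseux}
H=P(z)+V,\qquad V=\lambda\log|z|+2\Re\sum_sa_sz^s,
\end{equation}
where $P$ is a positive definite real quadratic form, $\lambda\in\R$, and the convergent sum runs over the $s\in\frac1d\Z$ with $s<2$ and $s\neq0,1$.
\end{claim}

Identify $S$ with a ring $\{\varrho_0<|\zeta|<\varrho_1\}$ with $H\to\infty$ as $|\zeta|\to\varrho_1$, and fix $h_1>\alpha$. By~\eqref{basic}, $\Lambda$ grows linearly. Using functions of $H$ in Dirichlet's principle, we see that for large $h$ the modulus of $\{h_1<H<h\}$ is at least $\int_{h_1}^h(2\Lambda)^{-1}\geq c\log h$. Thus $\varrho_1=\infty$. By Gr\"otzsch's inequality~\cite[Ch.~4]{Ahl}, a ring which separates the disc of radius $\varrho$ from the points $\zeta$ and $\infty$ has modulus at most $\frac1{2\pi}\log(4|\zeta|/\varrho)$. Therefore $H\leq C|\zeta|^C$ near infinity.

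The length of the curve $z(\gamma_h)$ is $\int|w|\,dy\leq(2T\Lambda)^{1/2}\leq C\sqrt h$. Let $z_+$ be the part of the Laurent series of $z$ with positive powers, so that $z-z_+$ is bounded near infinity. For $\zeta_0\in\gamma_h$, the maximum principle applied to $z_+-z_+(\zeta_0)$ inside $\gamma_h$ gives $|z_+(\zeta_0)|\leq C\sqrt h$. Hence
\begin{equation}\label{growth}
|z|^2\leq CH\leq C|\zeta|^C
\end{equation}
near infinity, and $z_+$ is a polynomial. It is not zero, because $\int_{H>h_1}|z'|^2dA=\int_{h_1}^\infty T\,dh=\infty$. Let $d$ be its degree.

The harmonic function $H-|z|^2$ has polynomial growth, and by~\eqref{growth} it is bounded below by $-(1-c)|z|^2$. Its expansion in the coordinate $z^{1/d}$ is thus $\lambda\log|z|+2\Re\sum_{s\leq2}a_sz^s$ with $|a_2|<\frac12$. The terms $s=0,1,2$ together with $|z|^2$ form a quadratic polynomial with positive definite Hessian. We translate $z$ so that its minimum is at the origin, and subtract the minimum value from $H$. Expanding the other terms in the new variable only produces negative or non-integer exponents. The claim is proved.

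\begin{claim}\label{c6}
The function $V$ in~\eqref{puiseux} vanishes identically.
\end{claim}

We use action-angle variables for $P$. Write
\[
z=\sqrt I\,(Ae^{i\theta}+Be^{-i\theta}),\qquad P(z)=I,\qquad|B|<|A|,\qquad\theta\in\R/2\pi d\,\Z,
\]
and let $\langle\cdot\rangle$ be the average in $\theta$. For large $h$ the curve $\gamma_h$ is a graph $I=I(h,\theta)$, defined by $I+V(I,\theta)=h$. The area form of the $z$-plane is a constant multiple of $dI\wedge d\theta$, so $T$ is a constant multiple of $\frac{d}{dh}\langle I(h,\cdot)\rangle$. Hence $\langle I\rangle-h$ is an affine function of $h$. It is $o(h)$ as $h\to\infty$, so it is constant.

The function $z^s=I^{s/2}A^se^{is\theta}(1+(B/A)e^{-2i\theta})^s$ only contains the frequencies $s,s-2,s-4,\dots$ None of them is zero for the exponents in~\eqref{puiseux}. Therefore $\langle V(h,\cdot)\rangle=\frac\lambda2\log h+\text{const}$. Let $\nu<2$ be such that $V$, $I\partial_IV$ and $I^2\partial_I^2V$ are $O(I^{\nu/2})$. Then
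\[
I(h,\theta)=h-V(h,\theta)+(V\partial_IV)(h,\theta)+O(h^{3\nu/2-2}).
\]
Taking averages, we find a constant $K$ such that
\begin{equation}\label{end}
\frac\lambda2\log h+K=\langle V\partial_IV\rangle(h)+O(h^{3\nu/2-2}).
\end{equation}

If some coefficient $a_s$ is non-zero, let $s$ be the largest such exponent. The function $V_s(\theta)=2\Re[a_s(Ae^{i\theta}+Be^{-i\theta})^s]$ is not identically zero. When $s>0$ or $\lambda=0$ we can take $\nu=s$, and the right-hand side of~\eqref{end} is
\begin{equation}\label{leading}
\frac s2\,\langle V_s^2\rangle\,h^{s-1}(1+o(1))\qquad\text{as }h\to\infty .
\end{equation}
For $s>1$ this grows faster than $\log h$, which is impossible. So all the exponents present in $V$ are smaller than $1$, and we can take $\nu<1$. The right-hand side of~\eqref{end} then tends to zero, which forces $\lambda=K=0$. Now~\eqref{leading} applies whenever some $a_s$ is non-zero, and it does not vanish for large $h$ because $s\neq0$. Hence all the $a_s$ are zero, and the claim is proved.

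\medskip
By Claims~\ref{c5} and~\ref{c6}, near the outer end $H$ is a quadratic polynomial in $\Re z$ and $\Im z$ with positive definite Hessian. By analyticity the same is true on $S$, and in particular near the original streamline. Since $\psi$ is analytic and $\Omega$ is connected, the first statement of the theorem follows.

For the second statement we may assume $\Delta\psi>0$, so that $\psi<0$ in $\Omega$. By Sard's theorem there is a regular level of $\psi$, and it consists of closed streamlines. If the flow at time $\tau>0$ is the identity, the minimal periods of the nearby streamlines vary continuously in the set $\{\tau/n:n\geq1\}$, so they are equal. Thus $\psi$ is a quadratic polynomial with positive definite Hessian. The set where this polynomial is negative is the interior of an ellipse. It contains $\Omega$ as an open and relatively closed subset, so it coincides with $\Omega$. \qed

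\begin{rem}
The classification in~\cite{OR} can also be obtained from the first few period constants, as is pointed out there. No such proof of Theorem~\ref{yud} is possible. Consider
\[
H=|z|^2+2\Re(a_2z^2+a_3z^3+\cdots),\qquad 0<a_2<\tfrac12 .
\]
For fixed $a_2$ and $k\geq1$, the coefficient of $h^k$ in $T$ is a polynomial in $a_3,\dots,a_{2k+2}$ and their conjugates. By scaling it is homogeneous of weight $2k$ when $a_n$ has weight $n-2$. In the above notation $\langle z^{2k+2}\rangle=\binom{2k+2}{k+1}(ABI)^{k+1}$, with $AB$ real and non-zero. So $a_{2k+2}$ enters only through a non-zero multiple of $\Re a_{2k+2}$. We can therefore prescribe the odd coefficients at will and choose $a_4,a_6,\dots$ successively so that all the period constants vanish. By Theorem~\ref{yud}, every non-quadratic series obtained in this way diverges. This may account for the computations reported in~\cite{DE}.
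\end{rem}

\begin{thebibliography}{99}

\bibitem{Agmon}
S.~Agmon,
\emph{Lectures on exponential decay of solutions of second-order elliptic equations},
Princeton University Press, Princeton (1982).

\bibitem{Ahl}
L.V.~Ahlfors,
\emph{Conformal invariants: topics in geometric function theory},
McGraw-Hill, New York (1973).

\bibitem{BBS}
R.~Berman, B.~Berndtsson, J.~Sj\"ostrand,
\emph{A direct approach to Bergman kernel asymptotics for positive line bundles},
Ark. Mat. {\bf 46} (2008) 197--217.

\bibitem{DE}
T.D.~Drivas, T.M.~Elgindi,
\emph{Singularity formation in the incompressible Euler equation in finite and infinite time},
EMS Surv. Math. Sci. {\bf 10} (2023) 1--100. arXiv:2203.17221.

\bibitem{DMSY}
T.D.~Drivas, G.~Misio{\l}ek, B.~Shi, T.~Yoneda,
\emph{Conjugate and cut points in ideal fluid motion},
Ann. Math. Qu\'ebec {\bf 46} (2022) 207--225. arXiv:2105.11869.

\bibitem{Duren}
P.L.~Duren,
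\emph{Theory of $H^p$ spaces},
Academic Press, New York (1970).

\bibitem{Dyn}
E.M.~Dyn'kin,
\emph{The pseudoanalytic extension},
J. Anal. Math. {\bf 60} (1993) 45--70.

\bibitem{FT}
C.~Foias, R.~Temam,
\emph{Gevrey class regularity for the solutions of the Navier--Stokes equations},
J. Funct. Anal. {\bf 87} (1989) 359--369.

\bibitem{Gav}
L.~Gavrilov,
\emph{Isochronicity of plane polynomial Hamiltonian systems},
Nonlinearity {\bf 10} (1997) 433--448.

\bibitem{Hor}
L.~H\"ormander,
\emph{$L^2$ estimates and existence theorems for the $\bar\partial$ operator},
Acta Math. {\bf 113} (1965) 89--152.

\bibitem{OR}
R.~Ortega, D.~Rojas,
\emph{A proof of Bertrand's theorem using the theory of isochronous potentials},
arXiv:1801.03081 (2018).

\bibitem{Urabe}
M.~Urabe,
\emph{Potential forces which yield periodic motions of a fixed period},
J. Math. Mech. {\bf 10} (1961) 569--578.

\bibitem{Yud}
V.I.~Yudovich,
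\emph{On the loss of smoothness of the solutions of the Euler equations and the inherent instability of flows of an ideal fluid},
Chaos {\bf 10} (2000) 705--719.

\end{thebibliography}
\end{document}
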